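\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{lemma}{Lemma}[section]
\newtheorem*{theorA}{Theorem~A}
\newtheorem*{theorB}{Theorem~B}
\newtheorem*{theorC}{Theorem~C}

\def\R{{\mathbb R}}
\def\Z{{\mathbb Z}}
\def\Prob{{\mathbb P}}
\def\Exp{{\mathbb E}}
\def\Event{{\mathcal E}}
\def\supp{{\rm supp\,}}
\def\conv{{\rm conv\,}}
\def\BM{{\rm d_{BM}}}
\def\unc{{\rm u}}

\title{On unconditional sections of polynomial dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
Let $\varepsilon\in(0,1]$. We prove that every origin-symmetric convex body in $\R^n$ has a central section of dimension
$\lfloor n^{c\varepsilon/\log(2/\varepsilon)}\rfloor$ within Banach--Mazur distance $1+\varepsilon$ of an unconditional body.
The earlier general estimate, due to N.~Alon and V.~Milman, was $\exp(c(\varepsilon)\sqrt{\log n})$.
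For every $k\leq n$, we also determine how close to unconditional the best $k$--dimensional section must be:
up to powers of $\log n$, the answer is $1+k/\sqrt{n}$.
Finally, we show that the logarithms cannot be removed, by constructing bodies all of whose sections of dimension
$n^{2/5+\delta}$ are at distance at least $c(\delta)\log n/\log\log n$ from every unconditional body.
\end{abstract}

\section{Introduction}

For two origin-symmetric convex bodies $K,K'$ of the same dimension, the Banach--Mazur distance $\BM(K,K')$ is the least $d$
such that $K\subset T(K')\subset dK$ for some linear map $T$. A basic question of asymptotic convex geometry is how well an arbitrary body
can be approximated, in this distance, by a body with a simple coordinate structure.

The largest distance from an $n$--dimensional body to the Euclidean ball is $\sqrt n$, by F.~John's theorem \cite{John}.
For the cube and the cross-polytope it is larger, as was shown by S.~Szarek \cite{Szarek}.
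K.~Tikhomirov \cite{Tikh} proved that it is larger by a power of $n$, and the correct order $n^{2/3+o(1)}$ was recently found by
O.~Friedland, A.~Naor and P.~Youssef \cite{FNY} (upper bound) and O.~Friedland \cite{Fr} (lower bound).
One may also admit as a model any {\it unconditional} body, that is, any body which is invariant under all changes of signs of the coordinates in some basis.
The worst distance is then still of order $\sqrt n$ \cite{FKP}. So, to find a good coordinate structure, one has to pass to sections.

For $1\leq k\leq n$, let $\unc(n,k)$ be the least number $U$ such that every origin-symmetric convex body in $\R^n$
has a $k$--dimensional central section within distance $U$ of an unconditional body.
Equivalently, every $n$--dimensional real normed space contains non-zero vectors $x_1,\dots,x_k$ such that
\begin{equation}\label{eq: unc}
\Big\|\sum_{i=1}^k\pm a_ix_i\Big\|\leq U\Big\|\sum_{i=1}^k a_ix_i\Big\|\quad\mbox{for all scalars $a_i$ and all signs.}
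\end{equation}
By duality, sections may be replaced with projections.
Estimating $\unc(n,k)$ is the finite-dimensional form of the unconditional basic sequence problem,
which in infinite dimensions has a negative answer \cite{GM}.

The Dvoretzky--Milman theorem \cite{Milman} gives $\unc(n,k)\leq 1+\varepsilon$ for $k\leq c(\varepsilon)\log n$
(for very small $\varepsilon$, see B.~Klartag--T.~Novikov \cite{KN} and B.~Klartag--S.~Moshe \cite{KM}).
D.~Amir and V.~Milman \cite{AmM1,AmM2} began the search for larger unconditional subspaces.
They, and later W.~T.~Gowers \cite{Go1,Go2}, obtained polynomial dimension under additional assumptions,
such as polynomial growth of the norms of random sums.
For general spaces, the best estimate we have found in the literature comes from a theorem of N.~Alon and V.~Milman of 1983 \cite{AlM}:
every $n$--dimensional space contains a $(1+\varepsilon)$--copy of $\ell_2^k$ or of $\ell_\infty^k$ with $k\geq\exp(c(\varepsilon)\sqrt{\log n})$.
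These two models cannot give more, as $\ell_p^n$ with $p=\sqrt{\log n}$ shows.
In the opposite direction, an example of T.~Figiel and W.~B.~Johnson \cite{FJ} gives $\unc(n,k)\geq ck/\sqrt n$.
Thus the largest dimension in which a bounded constant can be guaranteed was known only to lie between $\exp(c\sqrt{\log n})$ and $C\sqrt n$.
Our main result is that it grows polynomially.

\begin{theorA}
Let $n\geq 1$ and $\varepsilon\in(0,1]$. Every $n$--dimensional normed space has a subspace of dimension
$\lfloor n^{c\varepsilon/\log(2/\varepsilon)}\rfloor$ with a $(1+\varepsilon)$--unconditional basis, where $c>0$ is a universal constant.
\end{theorA}

The second result determines $\unc(n,k)$ for all $k$, up to logarithmic factors. It shows that the Figiel--Johnson example is essentially the worst one.

\begin{theorB}
There are universal constants $c,C>0$ such that for $n\geq 3$ and $1\leq k\leq n$,
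$$c\Big(1+\frac{k}{\sqrt n}\Big)\leq \unc(n,k)\leq C\Big(\log^2n+\frac{k}{\sqrt n}\log^6n\Big).$$
\end{theorB}

It is then natural to guess that a bounded constant is available in every dimension $n^{1/2-\delta}$. This is false.

\begin{theorC}
There are universal constants $c,C>0$ with the following property. Let $\delta\in(0,1/20)$, let $n$ be large enough in terms of $\delta$, and let
$n^{2/5+\delta}\leq k\leq n^{1/2-\delta}$. Then
$$c\delta^2\,\frac{\log n}{\log\log n}\leq \unc(n,k)\leq \frac{C}{\delta}\log n.$$
\end{theorC}

By Theorems~A and~C, the supremum of those $\alpha$ for which $\unc(n,\lfloor n^\alpha\rfloor)$ stays bounded belongs to $(0,2/5]$.
We do not determine its value, and we do not know whether the exponent in Theorem~A has to depend on $\varepsilon$.

The proofs start from the idea behind S.~Mazur's construction of basic sequences: a coordinate projection is bounded
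if the functional norming the projected vector almost vanishes on the discarded coordinates.
We split each functional into a sparse part and a part with small entries.
This is a classical device, which in \cite{Tikh} is applied to the coefficients of an inscribed cross-polytope.
Randomness disposes of the small entries, and the whole difficulty lies in the sparse part.
We control it by a recursion on the size of the support (Lemma~\ref{l: subsystem}) and by a conditioning argument (Lemma~\ref{l: core}).
The latter is similar in spirit to the passage to a spread subfamily in \cite{ALWZ}.
The use of concentration for blocks with random signs goes back to \cite{AmM1,AmM2,Go2}.
The example in Theorem~C is a randomized finite version of the coding of B.~Maurey and H.~Rosenthal \cite{MR}, combined with the example from \cite{FJ}.

Section~\ref{s: prelim} collects notation and quoted results. Section~\ref{s: subsystem} outlines the strategy and carries out its first step.
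The other two steps occupy Sections~\ref{s: signs} and~\ref{s: cubic}. The examples are constructed in Section~\ref{s: examples},
and the three theorems are deduced in Section~\ref{s: completion}.

\section{Preliminaries}\label{s: prelim}

All spaces are real, and $c,C$ denote positive universal constants which may change from line to line.
We write $[N]=\{1,\dots,N\}$, and $P_A$ for the coordinate projection onto a set of indices $A$.
A {\it $p$--random subset} of a finite set contains each element independently with probability $p$.
The symbols $\xi_i$ stand for independent uniform random signs.

\subsection{Systems of vectors}

A {\it system} is a finite family $(x_i)_{i\in V}$ of non-zero vectors in a normed space $X$; its {\it size} is $|V|$.
It is {\it $U$--unconditional} if \eqref{eq: unc} holds. Such a system is linearly independent.
For $S\subset V$ and a functional $f$ in the dual unit ball $B_{X^*}$, set
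$$f[S]:=\sum_{i\in S}|f(x_i)|,\qquad
w(S):=\max_{\pm}\Big\|\sum_{i\in S}\pm x_i\Big\|=\max_{f\in B_{X^*}}f[S].$$
We call $w(S)$ the {\it weight} of $S$. It is monotone and subadditive in $S$, and
$\|\sum_{i\in S}a_ix_i\|\leq w(S)\max_i|a_i|$. For each $S$ we fix a vector
$$y(S)=\sum_{i\in S}\pm x_i\quad\mbox{with}\quad\|y(S)\|=w(S).$$

The system is {\it $L$--cubic} if $w(V)\leq L\min_i\|x_i\|$.
Both properties, being $U$--unconditional and being $L$--cubic, pass to subsystems.
The next lemma is the blocking argument of R.~C.~James \cite{James}.

\begin{lemma}[Blocking]\label{l: James}
Let $L\geq 2$ and $\varepsilon\in(0,1]$. The span of an $L$--cubic system of size $m$ contains a $(1+\varepsilon)$--unconditional system of size
$\lfloor m^{\varepsilon/(8\log L)}\rfloor$.
\end{lemma}
\begin{proof}
Take a $\lambda$--cubic system of size $d^2$, scaled so that $\min\|x_i\|=1$, and split it into $d$ groups $S_1,\dots,S_d$ of size $d$.
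If $w(S_j)\leq\sqrt\lambda$ for some $j$, that group is $\sqrt\lambda$--cubic. Otherwise $y(S_1),\dots,y(S_d)$ is $\sqrt\lambda$--cubic.

Let $j$ be the least integer with $L^{2^{-j}}\leq 1+\varepsilon/3$, so that $2^j\leq 8\log L/\varepsilon$.
After $j$ such steps we get a $(1+\varepsilon/3)$--cubic system $(z_i)$ of the required size. Scale it so that $\min\|z_i\|=1$.
If $\max_i|a_i|=|a_l|=1$, then
$$1+\frac\varepsilon3\geq\Big\|\sum_i a_iz_i\Big\|\geq 2\|z_l\|-\Big\|a_lz_l-\sum_{i\neq l}a_iz_i\Big\|\geq 1-\frac\varepsilon3.$$
It remains to note that $(1+\varepsilon/3)/(1-\varepsilon/3)\leq 1+\varepsilon$.
\end{proof}

\subsection{Quoted results}

The proportional Dvoretzky--Rogers factorization of J.~Bourgain and S.~Szarek \cite{BoSz} states that,
for a universal constant $C_0$, every $n$--dimensional normed space contains $N\geq n/2$ vectors with
\begin{equation}\label{eq: DR}
\|a\|_\infty\leq\Big\|\sum_{i=1}^Na_ix_i\Big\|\leq C_0\|a\|_2,\qquad a\in\R^N.
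\end{equation}

M.~Talagrand's inequality \cite{Tal} states that if $G:\R^N\to\R$ is convex and $\sigma$--Lipschitz in the Euclidean metric, then
\begin{equation}\label{eq: Tal}
\Prob\{|G(\xi)-\Exp G(\xi)|>u\}\leq Ce^{-cu^2/\sigma^2},\qquad u>0.
\end{equation}

Let $R$ be a $p$--random subset of $V$, let $c_i\in[0,1]$ for $i\in V$, and put $\mu=p\sum_{i\in V}c_i$.
Since $\Exp\exp(\lambda\sum_{i\in R}c_i)\leq\exp(\mu(e^\lambda-1))$ for $\lambda\geq0$, we have the Chernoff bounds
\begin{equation}\label{eq: Chernoff}
\Prob\Big\{\sum_{i\in R}c_i\geq u\Big\}\leq\Big(\frac{e\mu}{u}\Big)^u,\qquad
\Prob\Big\{\sum_{i\in R}c_i\geq 2\mu+u\Big\}\leq e^{-u},\qquad u>0.
\end{equation}

Two more results are needed only for the examples. By B.~Kashin's theorem \cite{Kashin}, there are a universal constant $c_0>0$ and,
for every $n$, an $n$--dimensional subspace $F_n\subset\R^{2n}$ such that
\begin{equation}\label{eq: Kashin}
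\|x\|_1\geq c_0\sqrt n\,\|x\|_2,\qquad x\in F_n.
\end{equation}
By J.~Vaaler's theorem \cite{Vaaler}, every $k$--dimensional central section of $[-1,1]^{2n}$ has volume at least $2^k$.

\section{Strategy and random subsystems}\label{s: subsystem}

In view of Lemma~\ref{l: James}, a cubic system of polynomial size with a bounded constant is as good for us as an almost unconditional one.
Theorem~A will follow from three steps, each of which replaces the size of the system with a fixed power of it:
\begin{itemize}
\item Find a $C\log n$--unconditional system;
\item From a $U$--unconditional system, obtain a $(1+\varepsilon)$--unconditional one or a $CU/\varepsilon$--cubic one;
\item From a $C\log n$--cubic system, obtain a $4$--unconditional one or a $10$--cubic one.
\end{itemize}
The second step is used twice, before and after the third.

The first step also gives the upper bounds in Theorems~B and~C. We take a random subsystem of \eqref{eq: DR}.
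A functional norming a vector supported on $t$ selected indices may well be large on other selected indices.
The point is that it is large on {\it fewer than $(1-\gamma)t$} of them, so the error it causes is a projection of smaller rank.

\begin{lemma}[Random subsystems]\label{l: subsystem}
Let $x_1,\dots,x_N$ satisfy \eqref{eq: DR}, where $N$ exceeds a universal constant. Let $1\leq k\leq N/4$ and $1/\log N\leq\gamma\leq1/2$.
Then some $k$ of these vectors form a $U$--unconditional system with
$$U\leq\frac{C\log N}{\gamma}\Big(1+\frac{k^{1+\gamma}\log^4N}{\sqrt N}\Big).$$
\end{lemma}
\begin{proof}
We identify $a\in\R^N$ with $\sum a_ix_i$. Set $J:=\lceil\log N/\gamma\rceil\leq2\log^2N$, $\eta:=1/(4J)$, and
$$D:=\{0\}\cup\big\{\pm(1-\eta)^j:\;j=0,1,\dots,\;(1-\eta)^j\geq1/N\big\}.$$
Then $|D|\leq3+8J\log N\leq17\log^3N$. Let $R$ be a $p$--random subset of $[N]$, with $p:=4k/N$. For $1\leq t\leq k$ define
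$$Q_t:=\frac{400k|D|}{t},\qquad \tau_t:=C_0\Big(\frac{2ep\,Q_t^{1+2\gamma}}{t}\Big)^{1/2}.$$

Consider a vector $v\in D^N$ whose support $A$ has cardinality $t\in[k]$. Fix a non-random $f_v\in B_{X^*}$ with $f_v(v)=\|v\|$, and let
$$Z_v:=\{i\notin A:\;|f_v(x_i)|>\tau_t\}.$$
By \eqref{eq: DR} we have $\sum_if_v(x_i)^2\leq C_0^2$. Hence $|Z_v|\leq C_0^2/\tau_t^2$ and $\sum_i|f_v(x_i)|\leq C_0\sqrt N$.
The first bound in \eqref{eq: Chernoff} gives
$$\Prob\{|R\cap Z_v|\geq(1-\gamma)t\}\leq Q_t^{-(1+2\gamma)(1-\gamma)t}\leq Q_t^{-t},$$
and the second gives
$$\Prob\big\{f_v[R\setminus(A\cup Z_v)]\geq2pC_0\sqrt N+\tau_t\,t\log Q_t\big\}\leq Q_t^{-t}.$$
Here $\tau_t\,t\leq Ck\sqrt{|D|/N}\,Q_t^\gamma$, while $Q_t^\gamma\leq20k^\gamma\sqrt{|D|}$ and $\log Q_t\leq2\log N$.
So the threshold in the last event is at most
$$\Theta:=Ck^{1+\gamma}\log^4N/\sqrt N.$$

Both events depend only on $R\setminus A$, and are therefore independent of the event $\{A\subset R\}$.
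The sum of $\Prob\{\supp v\subset R\}$ over all $v\in D^N$ with $|\supp v|=t$ is at most
$\binom Nt|D|^tp^t\leq(Q_t/36)^t$. Thus, outside an event of probability at most $2\sum_{t\geq1}36^{-t}=2/35$,
\begin{equation}\label{eq: contraction}
|R\cap Z_v|<(1-\gamma)|\supp v|\quad\mbox{and}\quad f_v[R\setminus(\supp v\cup Z_v)]\leq\Theta
\end{equation}
for all $v\in D^N$ with $\supp v\subset R$ and $1\leq|\supp v|\leq k$.
By Chebyshev's inequality, $\Prob\{|R|<k\}\leq4/9$. Fix a realization with $|R|\geq k$ for which \eqref{eq: contraction} holds,
and a subset $I\subset R$ of cardinality $k$.

Let $v\in D^N$ be supported on $I$, and let $A\subset\supp v$ be non-empty.
Apply \eqref{eq: contraction} to $P_Av$, and put $A':=\supp v\cap Z_{P_Av}$. Then $|A'|<(1-\gamma)|A|$ and, since $\|v\|_\infty\leq1$,
$$\|P_Av\|=f_{P_Av}(P_Av)\leq\|v\|+\|P_{A'}v\|+\Theta.$$
After at most $J$ iterations the set becomes empty, because $(1-\gamma)^Jk<1$. Hence
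\begin{equation}\label{eq: grid}
\|P_Av\|\leq J(\|v\|+\Theta)\quad\mbox{for all $A\subset I$.}
\end{equation}

Now take any $a$ supported on $I$ with $\|a\|_\infty=1$, and let $M:=\max_A\|P_Aa\|$.
Choose $v\in D^N$ so that $v_i=0$ when $|a_i|<2/N$, and $v_i/a_i\in[1-\eta,1]$ otherwise.
A diagonal matrix with entries in $[0,1]$ is a convex combination of coordinate projections. Therefore, for every $A$,
$$\|P_A(a-v)\|\leq\eta M+2C_0/\sqrt N\leq\eta M+1.$$
With \eqref{eq: grid}, this gives $M\leq J(\|a\|+\eta M+1+\Theta)+\eta M+1$.
As $(J+1)\eta\leq1/2$ and $\|a\|\geq1$, we get $M\leq2J(3+\Theta)\|a\|$.
Every change of signs is a difference of two coordinate projections, so $(x_i)_{i\in I}$ is $4J(3+\Theta)$--unconditional.
\end{proof}

\section{Blocks with random signs}\label{s: signs}

In the second step we compare random sums over large sets with the weights of small sets.
If the random sums are much longer, their norms concentrate. If they are not, the small sets produce a cubic system.

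\begin{lemma}[Random signs]\label{l: signs}
There is a universal constant $C_{\text{\tiny\ref{l: signs}}}$ for which the following holds.
Let $\varepsilon\in(0,1]$, $U\geq1$, and let $k\geq C_{\text{\tiny\ref{l: signs}}}U/\varepsilon^2$ be an integer.
The span of any $U$--unconditional system of size $k^7$ contains a system of size $k$ which is either
$(1+\varepsilon)$--unconditional or $30U/\varepsilon$--cubic.
\end{lemma}
\begin{proof}
We may assume that $\|x_i\|=1$ for all $i$. Put $q:=k^4$ and $\kappa:=\varepsilon/15$; we may also assume that $k\geq U/\kappa^2$.
Partition the indices into $q$--element sets $T_1,\dots,T_{k^3}$, choosing each $T_l$ to have the largest weight among the $q$--element sets
disjoint from the earlier ones. The weights $w(T_l)$ are non-increasing and lie in $[1,q]$.

Split this sequence of sets into $k$ consecutive runs of length $k^2$. Since $q<2^k$, in one of the runs the weights lie in $[\theta/2,\theta]$,
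where $\theta$ is the weight of its first set. Let $V$ be the union of the sets in this run. By the greedy choice,
\begin{equation}\label{eq: greedy}
w(T)\leq\theta\quad\mbox{for all $T\subset V$ with $|T|\leq q$.}
\end{equation}
Partition $V$ into $S_1,\dots,S_k$, each a union of $k$ of the sets $T_l$, and let
$r_j:=\Exp\|\sum_{i\in S_j}\xi_ix_i\|$. Unconditionality gives $w(S_j)\leq Ur_j$.
If $r_j<\theta/\kappa$ for some $j$, then the $k$ vectors $y(T_l)$ with $T_l\subset S_j$ form a $2U/\kappa$--cubic system, and we are done.

Assume that $r_j\geq\theta/\kappa$ for all $j$. For $i\in S_j$ write $j(i):=j$ and $z_i:=x_i/r_j$, and let $y_j:=\sum_{i\in S_j}\xi_iz_i$.
For $a\in\R^k$ set
$$\Phi(a):=\Big\|\sum_ja_jy_j\Big\|,\qquad\Psi(a):=\Exp\,\Phi(a).$$
The function $\Psi$ is invariant under changes of signs, and $\Psi(a)\geq\|a\|_\infty$ by Jensen's inequality.
We have $\sum_{i\in V}|f(z_i)|\leq kU$ for all $f\in B_{X^*}$, so $\Phi$ and $\Psi$ are $kU$--Lipschitz with respect to $\|\cdot\|_\infty$.

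For $f\in B_{X^*}$, let $T(f)\subset V$ index the $q$ largest of the numbers $|f(z_i)|$.
By \eqref{eq: greedy}, their sum is at most $\kappa$. The remaining numbers are thus at most $\kappa/q$, and the sum of their squares is at most $kU/q=U/k^3$.
Fix $a$ with $\|a\|_\infty=1$. The function
$$G(\xi):=\sup_{f\in B_{X^*}}\sum_{i\in V\setminus T(f)}a_{j(i)}\xi_if(z_i)$$
is convex and $(U/k^3)^{1/2}$--Lipschitz, and for every choice of signs it differs from $\Phi(a)$ by at most $\kappa$. By \eqref{eq: Tal},
$$\Prob\{|\Phi(a)-\Psi(a)|>3\kappa\}\leq Ce^{-c\kappa^2k^3/U}\leq Ce^{-ck^2}.$$

The unit sphere of $\ell_\infty^k$ has a $\kappa/(kU)$--net of cardinality at most $(3kU/\kappa)^k\leq(3k^2)^k$.
Since $k$ is large, for some choice of signs we have $|\Phi-\Psi|\leq3\kappa$ on the net, and hence $|\Phi-\Psi|\leq5\kappa$ on the sphere.
Therefore $(1-\varepsilon/3)\Psi\leq\Phi\leq(1+\varepsilon/3)\Psi$, and $y_1,\dots,y_k$ is $(1+\varepsilon)$--unconditional.
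\end{proof}

\section{Unconditional blocks of cubic systems}\label{s: cubic}

This section removes the logarithm. Random signs are no longer suitable, because in a cubic system a random sum over $S$
may be much shorter than $y(S)$. We keep the extremal signs and make the {\it set} $S$ random instead.

We need $k$ independent random sets on which any given functional has small total mass, apart from a few exceptional indices.
A subset of a $p$--random set receives at most about a fraction $p$ of the mass, so $k$ independent copies would seem to require $p<1/k$.
We can afford only $p$ of order $1/L$. The next lemma resolves this: after conditioning, the mass received by the random set is charged to a small
non-random set $W$, and different copies can be given disjoint sets $W$.

\begin{lemma}[Localization]\label{l: core}
Let $(x_i)_{i\in V}$ be a system with $w(V)\leq L$, where $L\geq2$. Let $p:=1/(100L)$, and let $k\geq800L$ be an integer.
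Let $\mathcal S$ be a family of subsets of $V$, each of cardinality at most $k^9$, such that a $p$--random subset of $V$ contains a member of $\mathcal S$
with probability at least $1/2$. Then there are a non-random set $W\subset V$ with $|W|\leq2k^{21}$ and a random set $S\in\mathcal S$ such that
\begin{itemize}
\item[(i)] $\Prob\{i\in S\}\leq k^{-12}$ for every $i\notin W$;
\item[(ii)] for every fixed $f\in B_{X^*}$, with probability at least $1-2e^{-k^2}$ there is $T\subset S$ with $|T|\leq k^7$ and
$f[S\setminus T]\leq3pf[W]+k^{-2}$.
\end{itemize}
\end{lemma}
\begin{proof}
Let $R$ be a $p$--random subset of $V$, and let $\Event_0$ be the event that it contains a member of $\mathcal S$.
On $\Event_0$, select such a member $S=S(R)$. Put $W_0:=\emptyset$.

Suppose that $\Event_l$ and $W_l$ have been defined. If there is a non-random set $Z\subset V\setminus W_l$ with
\begin{equation}\label{eq: increment}
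|Z|\leq k^{12}\quad\mbox{and}\quad\Prob\big\{|S\cap Z|\geq k^6\;\big|\;\Event_l\big\}>e^{-k^2},
\end{equation}
set $W_{l+1}:=W_l\cup Z$ and $\Event_{l+1}:=\Event_l\cap\{|S\cap Z|\geq k^6\}$. Otherwise stop.
On $\Event_l$ we have $lk^6\leq|S\cap W_l|\leq k^9$, so the process stops at some $l\leq k^3$. For this $l$,
$$\Prob(\Event_l)\geq\tfrac12e^{-k^5},\qquad|W_l|\leq k^{15}.$$
The required random set is $S$ conditioned on $\Event_l$.
Let $W$ consist of $W_l$ and of all $i$ with $\Prob\{i\in S\,|\,\Event_l\}>k^{-12}$.
There are at most $k^{21}$ such indices, since $|S|\leq k^9$. This gives the bound on $|W|$ and property (i).

Fix $f\in B_{X^*}$. Outside $W$, consider $Z:=\{i\in V\setminus W:\;|f(x_i)|>k^{-11}\}$.
We have $|Z|\leq Lk^{11}\leq k^{12}$. As no set satisfies \eqref{eq: increment}, with conditional probability at least $1-e^{-k^2}$ we have $|S\cap Z|<k^6$.
Moreover, we always have
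$$f[S\setminus(W\cup Z)]\leq k^9\cdot k^{-11}=k^{-2}.$$
Inside $W$, consider $Z':=\{i\in W:\;|f(x_i)|>pf[W]/k^6\}$, so that $|Z'|\leq k^6/p$.
The second bound in \eqref{eq: Chernoff}, with $u=k^6$, gives
$$\Prob\big\{f[(R\cap W)\setminus Z']>3pf[W]\big\}\leq e^{-k^6}$$
(this is trivial if $f[W]=0$). Conditionally on $\Event_l$, the probability is at most $2e^{k^5-k^6}\leq e^{-k^2}$.
Since $S\subset R$ and $k^6+k^6/p\leq k^7$, property (ii) holds with $T:=S\cap(Z\cup Z')$.
\end{proof}

\begin{lemma}[Blocks of a cubic system]\label{l: cubic}
Let $L\geq2$, and let $k\geq(800L)^{\log_2L}$ be an integer.
The span of any $L$--cubic system of size $k^{24}$ contains a system of size $k$ which is either $4$--unconditional or $10$--cubic.
\end{lemma}
\begin{proof}
Scale the system so that $\min\|x_i\|=1$; its total weight is then at most $L$. Put $p:=1/(100L)$, and note that $k\geq800L$.

\medskip
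{\it Stabilizing the weight.} Call a set of indices {\it $h$--bounded} if each of its subsets of cardinality at most $k^9$ has weight at most $h$.
Let $l\geq0$ be the largest integer for which there is a $2^{-l}L$--bounded set $V$ with $|V|\geq(p/8)^lk^{24}$.
Such a set exists for $l=0$, and a non-empty set can be $h$--bounded only if $h\geq1$. So $l$ is well defined and $l\leq\log_2L$.
Fix this $V$, and let $h:=2^{-l}L\geq1$. The assumption on $k$ gives $|V|\geq k^{23}$.

Call a set $S$ {\it heavy} if $|S|\leq k^9$ and $w(S)>h/2$. By the maximality of $l$,
\begin{equation}\label{eq: rich}
\mbox{every subset of $V$ with at least $p|V|/8$ elements contains a heavy set.}
\end{equation}

\medskip
{\it Removing small sets.} Take a maximal family of disjoint sets $T\subset V$ with $|T|\leq k^8$ and $w(T)>h/10$.
The union of any $k$ of them has weight at most $h$, since $V$ is $h$--bounded.
So, if the family has at least $k$ members, the corresponding vectors $y(T)$ give a $10$--cubic system of size $k$.
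Otherwise we delete all members of the family from $V$. We are left with a set $V_0$ such that $|V\setminus V_0|\leq k^9$ and
\begin{equation}\label{eq: light}
w(T)\leq h/10\quad\mbox{for all $T\subset V_0$ with $|T|\leq k^8$.}
\end{equation}

\medskip
{\it Choosing the blocks.} For $j=1,\dots,k$ in turn, apply Lemma~\ref{l: core} to the set
$V_j:=V_0\setminus(W_1\cup\dots\cup W_{j-1})$ and the family of its heavy subsets. This produces $W_j\subset V_j$ and a random heavy set $S_j\subset V_j$.
The lemma is applicable because $|V_j|\geq|V|-k^9-2k^{22}\geq|V|/2$. Indeed, by Chebyshev's inequality, a $p$--random subset of $V_j$
then has at least $p|V|/8$ elements with probability at least $1/2$, and we can use \eqref{eq: rich}.

Take $S_1,\dots,S_k$ independent and set $y_j:=y(S_j)$, so that $\|y_j\|>h/2$.
The sets $W_j$ are disjoint. Hence, for $j\neq j'$, every index lies outside $W_j$ or outside $W_{j'}$, and property (i) gives
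$$\Prob\{S_j\cap S_{j'}\neq\emptyset\}\leq k^{-12}(\Exp|S_j|+\Exp|S_{j'}|)\leq2k^{-3}.$$
Thus the sets $S_j$ are pairwise disjoint with probability at least $1-1/k$.

Let $D:=k^{-1}\Z\cap[-1,1]$. For every $A\subset[k]$ and $v\in D^A$, choose a functional $f_{A,v}\in B_{X^*}$ which norms $\sum_{j\in A}v_jy_j$
and depends only on $(S_j)_{j\in A}$. For $j\notin A$ the set $S_j$ is independent of $f_{A,v}$, so property (ii) applies to this functional and this set.
There are $(2k+2)^k$ pairs $(A,v)$, and
$$\frac1k+2k(2k+2)^ke^{-k^2}<1.$$
We can therefore fix a realization in which the $S_j$ are disjoint and the conclusion of (ii) holds for all $(A,v)$ and all $j\notin A$.

Given $f=f_{A,v}$, let $T_j\subset S_j$, $j\notin A$, be the sets provided by (ii).
They are disjoint, and their union is a subset of $V_0$ with at most $k^8$ elements. By \eqref{eq: light} and the disjointness of the $W_j$,
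\begin{equation}\label{eq: annihilate}
\sum_{j\notin A}|f(y_j)|\leq f\Big[\bigcup_{j\notin A}T_j\Big]+3p\sum_{j\notin A}f[W_j]+\frac1k\leq\frac h{10}+3pL+\frac1k\leq\frac h5.
\end{equation}

\medskip
{\it Unconditionality.} Identify $a\in\R^k$ with $\sum a_jy_j$. Since the $S_j$ are disjoint, $\|a\|\leq L\|a\|_\infty$.
Let $\|a\|_\infty=1$ and $A\subset[k]$. Choose $v\in D^A$ with $\|P_Aa-v\|_\infty\leq1/k$. By \eqref{eq: annihilate},
$$\|P_Aa\|\leq f_{A,v}(P_Aa)+\frac{2L}k\leq\|a\|+\frac h5+\frac{2L}k\leq\|a\|+\frac h4.$$
Taking $A=\{j\}$ with $|a_j|=1$, we see that $\|a\|\geq h/4$. Consequently $\|P_Aa\|\leq2\|a\|$ for every $A$, and
$y_1,\dots,y_k$ is $4$--unconditional.
\end{proof}

\section{Constructing the examples}\label{s: examples}

In this section, vectors in $\R^{2n}$ are viewed as functions on $\Omega:=[2n]$, and $F_n$ is the subspace from \eqref{eq: Kashin}.
We will use the identity
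\begin{equation}\label{eq: maxsign}
\max_\pm\Big\|\sum_i\pm x_i\Big\|_\infty=\max_{\omega\in\Omega}\sum_i|x_i(\omega)|.
\end{equation}
The first lemma is the estimate of Figiel and Johnson \cite{FJ}. We include a short proof.

\begin{lemma}\label{l: FJ}
If $x_1,\dots,x_k$ is a $U$--unconditional system in $(F_n,\|\cdot\|_\infty)$, then $U\geq c_0k/(2e\sqrt n)$.
\end{lemma}
\begin{proof}
Assume that $\|x_i\|_2=1$ for all $i$. If $\|\sum a_ix_i\|_\infty\leq1$, then by \eqref{eq: Kashin} and \eqref{eq: maxsign},
$$c_0\sqrt n\sum_i|a_i|\leq\sum_{\omega}\sum_i|a_ix_i(\omega)|\leq2nU.$$
So the section of $[-1,1]^{2n}$ by the span of the system lies in $(2U\sqrt n/c_0)\,\conv\{\pm x_i\}$.
By Hadamard's inequality, $\conv\{\pm x_i\}$ has volume at most $2^k/k!\leq(2e/k)^k$. Vaaler's theorem gives the result.
\end{proof}

For Theorem~C we renorm $F_n$. Fix $\delta\in(0,1/20)$. For the rest of the section, $n$ is large in terms of $\delta$, and
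$$\Lambda:=\lceil\log n\rceil,\quad\ell:=\Big\lfloor\frac{\delta\log n}{5\log\Lambda}\Big\rfloor,\quad m:=\lceil n^{2/5}\rceil,\quad
t_j:=\lceil n^{1/5}\rceil\Lambda^{2j}\;\;(0\leq j\leq\ell).$$
Note that
\begin{equation}\label{eq: sizes}
t_\ell\leq t_0n^{2\delta/5},\qquad t_1+\dots+t_j\leq2t_j,\qquad t_{j+1}/\ell\geq5t_j\log n.
\end{equation}

A {\it history of length $j$}, where $0\leq j\leq\ell$, is a tuple $H=(\nu,B_1,\dots,B_j)$ with $\nu\in[3n]$, $B_i\subset\Omega$ and $|B_i|=t_i$.
There are at most $3n(2n)^{2t_j}\leq n^{4t_j}$ such tuples.
Suppose that a set $V(H)\subset\Omega$ is assigned to every history of length less than $\ell$.
A {\it chain} is a history of length $\ell$ such that $B_{j+1}\subset V(\nu,B_1,\dots,B_j)$ for all $0\leq j<\ell$.
A history $H$ of length $j<\ell$ is {\it exceptional} for a set $S\subset\Omega$ if $|V(H)\cap S|\geq t_{j+1}/\ell$.

\begin{lemma}[Random coding]\label{l: coding}
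The sets $V(H)$ can be chosen so that
\begin{itemize}
\item[(a)] every $m$--element subset of $\Omega$ contains all the sets $B_1,\dots,B_\ell$ of some chain;
\item[(b)] for every $S\subset\Omega$ with $|S|\leq n^{2/5-\delta}$, at most $\ell n$ histories are exceptional.
\end{itemize}
\end{lemma}
\begin{proof}
Let the $V(H)$ be independent $\rho$--random subsets of $\Omega$, where $\rho:=4t_\ell/m<1$.

Fix an $m$--element set $Y$ and $\nu\in[3n]$. Try to build a chain by letting $B_{j+1}$ consist of the first $t_{j+1}$ elements of $Y\cap V(\nu,B_1,\dots,B_j)$.
Each step examines a new random set, and by Chebyshev's inequality it fails with probability at most $1/t_\ell$.
The attempt thus succeeds with probability at least $1/2$, independently for different $\nu$.
Hence (a) fails with probability at most $2^{2n}2^{-3n}$.

Fix $S$ as in (b) and $j<\ell$. By \eqref{eq: sizes}, $\rho|S|\leq4t_0n^{-3\delta/5}\leq e^{-2}t_{j+1}/\ell$.
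By \eqref{eq: Chernoff}, a given history of length $j$ is exceptional with probability at most $e^{-t_{j+1}/\ell}\leq n^{-5t_j}$.
By independence, the probability that there are $n$ exceptional histories of length $j$ is at most $(n^{4t_j}n^{-5t_j})^n\leq n^{-n}$.
Hence (b) fails with probability at most $\ell\,2^{2n}n^{-n}$.
\end{proof}

Fix such sets $V(H)$. For a history $H=(\nu,B_1,\dots,B_j)$ and $x\in\R^\Omega$, put
$$g_H(x):=\sum_{i=1}^j\frac1{t_i}\sum_{\omega\in B_i}x(\omega).$$
Define a norm by
$$\|x\|_*:=\max\Big(\|x\|_\infty,\;\max_{H\text{ a chain}}|g_H(x)|\Big).$$
Then $\|x\|_\infty\leq\|x\|_*\leq\ell\|x\|_\infty$.
The next lemma finds, in any large unconditional system in $F_n$, many almost disjoint vectors of small Euclidean norm.

\begin{lemma}\label{l: peaks}
Let $x_1,\dots,x_k$ be a $\log^2n$--unconditional system in $(F_n,\|\cdot\|_\infty)$, where $k\geq n^{2/5+\delta}$.
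Rescale the vectors so that $\|x_i\|_\infty=x_i(\omega_i)=1$ for some $\omega_i\in\Omega$.
Then there is $I\subset[k]$ with $|I|=m$ such that, for all $i\in I$ and $\omega\in\Omega$,
\begin{equation}\label{eq: peaks}
\|x_i\|_2\leq n^{1/10-\delta}\log^6n,\qquad\sum_{j\in I}|x_j(\omega)|\leq\frac4\delta,\qquad\sum_{j\in I\setminus\{i\}}|x_j(\omega_i)|\leq\frac12.
\end{equation}
\end{lemma}
\begin{proof}
Let $M:=\max_\omega\sum_i|x_i(\omega)|$. Then $\sum_ix_i(\omega)^2\leq M$ for every $\omega$.
By \eqref{eq: maxsign}, unconditionality and the usual bound for a maximum of subgaussian variables,
$$M\leq\log^2n\;\Exp\Big\|\sum_i\xi_ix_i\Big\|_\infty\leq\log^2n\,\sqrt{2M\log(4n)}.$$
So $M\leq3\log^5n$. By \eqref{eq: Kashin}, $\sum_i\|x_i\|_2\leq2\sqrt nM/c_0$.
Hence the first inequality in \eqref{eq: peaks} holds on a set $I_0$ of at least $k/2$ indices.

Let $R$ be a $p$--random subset of $I_0$, with $p:=16n^{-\delta}$. By \eqref{eq: Chernoff}, for each $\omega$,
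$$\Prob\Big\{\sum_{j\in R}|x_j(\omega)|\geq\frac4\delta\Big\}\leq(epM)^{4/\delta}\leq n^{-2}.$$
Call $i\in R$ bad if $\sum_{j\in R\setminus\{i\}}|x_j(\omega_i)|>1/2$. By Markov's inequality, the expected number of bad indices is at most $2pM\cdot p|I_0|$,
and $pM\to0$ as $n\to\infty$. Thus, with probability tending to one, $|R|\geq p|I_0|/2$, at most $p|I_0|/4$ indices are bad,
and $\sum_{j\in R}|x_j(\omega)|\leq4/\delta$ for all $\omega$.
At least $p|I_0|/4\geq2n^{2/5}\geq m$ indices of $R$ are then not bad, and any $m$ of them will do.
\end{proof}

\begin{lemma}[Conditionality of large systems]\label{l: conditional}
If a system of size $k\geq n^{2/5+\delta}$ in $(F_n,\|\cdot\|_*)$ is $U$--unconditional, then $U\geq\delta\ell/20$.
\end{lemma}
\begin{proof}
We may assume that $U\leq\ell$. The system is then $\ell^2$--unconditional for $\|\cdot\|_\infty$, so Lemma~\ref{l: peaks} applies.
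The points $\omega_i$, $i\in I$, are distinct by \eqref{eq: peaks}. By Lemma~\ref{l: coding}(a), they contain the sets $B_1,\dots,B_\ell$ of a chain.
Let $T:=\{i\in I:\;\omega_i\in B_1\cup\dots\cup B_\ell\}$, so that $|T|\leq2t_\ell$.
The function $\sum_{i\in T}x_i$ is at least $1/2$ on every $B_j$, and hence
\begin{equation}\label{eq: large}
\Big\|\sum_{i\in T}x_i\Big\|_*\geq\frac\ell2.
\end{equation}

We now show that $y:=\sum_{i\in T}\xi_ix_i$ has a small norm for some choice of signs. Put $\Delta:=4/\delta$; then $\|y\|_\infty\leq\Delta$ always.
Consider the non-random set
$$S:=\Big\{\omega:\;\sum_{i\in T}x_i(\omega)^2>\log^{-4}n\Big\}.$$
By \eqref{eq: sizes} and \eqref{eq: peaks}, $|S|\leq2t_\ell\,n^{1/5-2\delta}\log^{16}n\leq n^{2/5-\delta}$.
So at most $\ell n$ histories are exceptional for $S$.

For $\omega\notin S$, Hoeffding's inequality and $\ell\leq\log n$ give
$$\Prob\{|y(\omega)|>1/\ell\}\leq2\exp(-\tfrac12\log^2n).$$
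For any history $H$, we have $|g_H(x_i)|\leq\ell\|x_i\|_2/\sqrt{t_0}\leq\ell n^{-\delta}\log^6n$ for $i\in T$, and $\sum_{i\in T}|g_H(x_i)|\leq\ell\Delta$.
Therefore $\sum_{i\in T}g_H(x_i)^2\leq n^{-\delta/2}$, and
$$\Prob\{|g_H(y)|>1\}\leq2\exp(-\tfrac12n^{\delta/2}).$$
By the union bound, we can fix the signs so that $|y|\leq1/\ell$ outside $S$, and $|g_H(y)|\leq1$ for every exceptional $H$.

Take an arbitrary chain $H'=(\nu',B_1',\dots,B_\ell')$. Let $j<\ell$ be the length of its longest exceptional initial segment, with $j:=0$ if there is none.
The averages of $y$ over $B_1',\dots,B_j'$ add up to at most $1$ in absolute value. The average over $B_{j+1}'$ is at most $\Delta$ in absolute value.
For $i>j+1$, the initial segment of length $i-1$ is not exceptional, so $|B_i'\cap S|<t_i/\ell$, and the average of $|y|$ over $B_i'$ is at most $(\Delta+1)/\ell$.
Altogether $|g_{H'}(y)|\leq2\Delta+2\leq10/\delta$. Thus $\|y\|_*\leq10/\delta$, and comparison with \eqref{eq: large} completes the proof.
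\end{proof}

\section{Completion of the proofs}\label{s: completion}

\begin{proof}[Proof of Theorem~B]
The lower bound follows from Lemma~\ref{l: FJ} and $\unc(n,k)\geq1$.
John's theorem gives $\unc(n,k)\leq\sqrt k$, which implies the upper bound when $k>n/8$ or when $n$ is bounded.
In the remaining case, apply Lemma~\ref{l: subsystem} to the vectors from \eqref{eq: DR} with $\gamma:=1/\log N$, and note that $k^\gamma\leq e$.
\end{proof}

\begin{proof}[Proof of Theorem~C]
The lower bound is Lemma~\ref{l: conditional}. For the upper bound, apply Lemma~\ref{l: subsystem} with $\gamma:=\delta$.
Since $k^{1+\delta}\leq n^{1/2-\delta/2}$, the expression in parentheses there is at most $2$ for large $n$.
\end{proof}

\begin{proof}[Proof of Theorem~A]
If $n^{c\varepsilon/\log(2/\varepsilon)}<2$, any line will do. Otherwise $n\geq(2/\varepsilon)^{(\log2)/c}$.
By choosing $c$ small, we may thus assume that $n$ exceeds any prescribed universal power of $2/\varepsilon$.
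This ensures all the conditions on sizes below. Set
$$k_0:=\lfloor n^{1/4}\rfloor,\qquad k_1:=\lfloor k_0^{1/7}\rfloor,\qquad k_2:=\lfloor k_1^{1/24}\rfloor,\qquad k_3:=\lfloor k_2^{1/7}\rfloor\geq n^{1/5000}.$$

Let $X$ be an $n$--dimensional normed space. By \eqref{eq: DR} and Lemma~\ref{l: subsystem} with $\gamma=1/2$, it contains a $C\log n$--unconditional system of size $k_0$.
Lemma~\ref{l: signs}, with $1$ in place of $\varepsilon$, gives a system of size $k_1$ which is $2$--unconditional or $L$--cubic, where $L=C\log n$.
In the second case Lemma~\ref{l: cubic} applies with $k=k_2$, because
$$(800L)^{\log_2L}\leq\exp\big(C(\log\log n)^2\big)\leq k_2.$$
So in both cases $X$ contains a system of size $k_2$ which is $4$--unconditional or $10$--cubic.

If this system is $4$--unconditional, apply Lemma~\ref{l: signs} once more, now with the given $\varepsilon$ and with
$k=k_3\geq4C_{\text{\tiny\ref{l: signs}}}/\varepsilon^2$.
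We conclude that $X$ always contains a system of size $k_3$ which is $(1+\varepsilon)$--unconditional or $120/\varepsilon$--cubic.
In the last case, Lemma~\ref{l: James} yields a $(1+\varepsilon)$--unconditional system of size
$$\big\lfloor k_3^{\,\varepsilon/(8\log(120/\varepsilon))}\big\rfloor\geq\big\lfloor n^{c\varepsilon/\log(2/\varepsilon)}\big\rfloor.$$
This proves the theorem.
\end{proof}

\end{document}
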